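\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rk}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks

\begin{document}
\title[Classification of blow-up for Yang-Mills heat flow]{Classification of blow-up for the $SO(d)$-equivariant Yang-Mills heat flow in dimensions $d\ge 10$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite time singularities of the equivariant Yang-Mills heat flow
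\[
\partial_tu-\partial_r^2u-\frac{d-3}{r}\partial_ru+\frac{d-2}{r^2}u(1-u)(2-u)=0
\]
for $d\ge10$ and arbitrary bounded regular data. Every singularity is a single bubble $Q(r/\lambda(t))$, and $\lambda(t)\sim c(T-t)^{l/\gamma(d)}$ for some positive integer $l$. The one exception is $d=10$, $l=1$, where
\[
\lambda(t)\sim\sqrt{\frac{T-t}{|\log(T-t)|}}
\]
with no free constant. Every $l$ occurs for every $d\ge10$. The data with $l=1$ form an open set which is dense among all data that blow up. The flow has a unique bounded continuation, whose singular times are isolated.
\end{abstract}
\maketitle

\noindent\textbf{KEYWORDS:} Yang-Mills heat flow; Type II blow-up; Classification; Frequency function; Generic singularities.

\noindent\textbf{MSC:} 35B44, 35B40, 35K58, 58E15

\section{Introduction}

Let $A$ be a connection on a principal bundle over a $d$-dimensional Riemannian manifold, with curvature $F_A$. The Yang-Mills heat flow $\partial_tA=-D_A^*F_A$ is the negative gradient flow of $\frac12\int|F_A|^2$. On the trivial bundle $\mathbb R^d\times SO(d)$ it preserves the class of equivariant connections
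\[
(A_j)^a_b(x)=\frac{u(r)}{r^2}\big(\delta_j^ax^b-\delta_j^bx^a\big),\qquad r=|x|.
\]
With the conventions of \cite{Yi}, the flow in this class is
\begin{equation}\label{YM}
\partial_tu-\partial_r^2u-\frac{d-3}{r}\partial_ru+\frac{d-2}{r^2}u(1-u)(2-u)=0,\qquad u(0,\cdot)=u_0 .
\end{equation}
The equation is invariant under $u\mapsto2-u$ and under $u\mapsto u(t/\lambda^2,r/\lambda)$. The scaling multiplies the energy by $\lambda^{d-4}$, so the problem is supercritical for $d\ge5$.

There is no finite time blow-up for $d\le4$, by R\aa de \cite{Ra} and Waldron \cite{Wa}. Blow-up for $d\ge5$ goes back to Naito \cite{Na} and Grotowski \cite{Gr}. For $5\le d\le9$, Weinkove \cite{We} found an explicit self-similar solution. Its equivariant stability is due to Donninger and Sch\"orkhuber \cite{DS} and Glogi\'c and Sch\"orkhuber \cite{GS}; see Greilhuber and Wallauch \cite{GW} for mode stability without symmetry when $d=5$. For $d\ge10$, Bizo\'n and Wasserman \cite{BW} ruled out self-similar blow-up for \eqref{YM}. For $d\ge11$ and each integer $l\ge1$, Yi \cite{Yi} constructed $(l-1)$-codimension stable solutions which concentrate a stationary state at the scale $(T-t)^{l/\gamma}$, where
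\[
\gamma=\frac{d-4-\sqrt{(d-6)^2-12}}2 .
\]
Bensouilah, Duong and Ghoul \cite{BDG} obtained these rates by another method, with compactly supported data. Both works concern specially prepared data, and both exclude $d=10$. In that dimension, type II blow-up with a different rate is conjectured in \cite[Remark 1.2]{Yi}.

Quantized rates of this kind were discovered by Herrero and Vel\'azquez \cite{HV} for the supercritical semilinear heat equation. For the harmonic map heat flow they were derived formally by Biernat \cite{Bi} and constructed in \cite{BS1,GIN}; the cases with a neutral mode are treated in \cite{Gh,BS2}. Less is known in the converse direction. Matano \cite{Ma} and Mizoguchi \cite{Mi} used braid groups to show that, under additional hypotheses, radial type II solutions of the semilinear heat equation have one of the rates of \cite{HV} up to bounded factors. For energy-critical heat flows, see the classifications of Kim and Merle \cite{KM} and Jeong and Kim \cite{JK}. We know of no earlier classification for \eqref{YM} with $d\ge10$.

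To state our result, let $Q$ be the stationary solution of \eqref{YM} with $Q(r)=\frac12r^2+O(r^4)$ at the origin. For $d\ge10$ it satisfies $1-Q(r)\sim\alpha r^{-\gamma}$ at infinity, with $\alpha>0$ (Lemma \ref{ground}). Let $X$ be the space of continuous functions on $(0,\infty)$ with
\[
\|u_0\|_X:=\sup_{r>0}\,(1+r^{-2})|u_0(r)|<\infty .
\]
It contains every bounded $u_0$ which is \emph{smooth}, by which we mean that it defines a smooth connection. For $u_0\in X$, the bounded solution of \eqref{YM} is smooth on a maximal interval $0<t<T(u_0)$; see Section \ref{s2}. Put $\BB:=\{u_0\in X:T(u_0)<\infty\}$.

\begin{thm}\label{main}
Let $d\ge10$.

\textnormal{(i) (Classification)} For every $u_0\in\BB$, with $T=T(u_0)$, there is an integer $l\ge1$ such that
\begin{equation}\label{decomp}
u(t,r)=Q\Big(\frac r{\lambda(t)}\Big)+q\Big(t,\frac r{\lambda(t)}\Big),\qquad\lim_{t\to T}\ \sup_{y>0}\frac{|q(t,y)|}{y^2}=0,
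\end{equation}
where
\begin{equation}\label{rate}
\lambda(t)=(1+o(1))\begin{cases}
c\,|T-t|^{l/\gamma}\ \text{ for some }c>0,&(d,l)\ne(10,1),\\[1mm]
|T-t|^{1/2}\,\big|\log|T-t|\big|^{-1/2},&(d,l)=(10,1).
\end{cases}
\end{equation}
If $u_0$ vanishes for large $r$, then also $\|\nabla^mq(t)\|_{L^2(y^{d-3}\mathrm dy)}\to0$ for all integers $m>\frac{d-2}2$. We write $\BB_l$ for the set of data with a given $l$.

\textnormal{(ii) (Existence)} For every $l\ge1$ there are smooth compactly supported $u_*,g_1,\dots,g_{l-1}$ and $\varepsilon>0$ with the following property. Whenever $\|q_0\|_X\le\varepsilon$, there is $p\in[-1,1]^{l-1}$ such that $u_*+q_0+\sum_jp_jg_j\in\BB_l$.

\textnormal{(iii) (Genericity)} The set $\BB_1$ is open in $X$ and dense in $\BB$. More precisely, each $u_0\in\BB$ has a neighborhood in $X$ in which every $\tilde u_0\ge u_0$ with $\tilde u_0\ne u_0$ belongs to $\BB_1$.

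\textnormal{(iv) (Continuation)} For every $u_0\in X$, equation \eqref{YM} has exactly one bounded solution on $[0,\infty)\times(0,\infty)$. For all $t>0$ outside a set with no finite accumulation point, one of $u(t)$ and $2-u(t)$ is smooth. On both sides of each exceptional time $T$, this function satisfies \eqref{decomp} and \eqref{rate}, with the same $l$ and $c$ on the two sides. The value $u(t,0)\in\{0,2\}$ jumps at $T$ if and only if $l$ is odd.
\end{thm}

\begin{rk}
Part (ii) is $(l-1)$-codimension stability in the sense of \cite[Remark 1.1]{Yi}, with the norm of $X$ in place of Sobolev norms. The range of $m$ in (i) covers, by interpolation, the range in \cite[Theorem 1.1]{Yi}. For $d\ge11$, the existence of these regimes and the stability of the constructed $l=1$ solutions are due to \cite{Yi,BDG}. What is new is that there is no other blow-up, that every $l=1$ solution is stable, that $\bigcup_{l\ge2}\BB_l$ is nowhere dense, the description of the continuation, and the whole case $d=10$. The last item confirms the conjecture in \cite{Yi}. All statements are within the equivariant class.
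\end{rk}

\begin{rk}
We also find the profile at the blow-up time; see \eqref{final}. As $r\to0$, one has $1-u(T,r)\sim(-1)^lc'r^{2l-\gamma}$ with $c'>0$, except that $u(T,r)-1\sim1/(8|\log r|)$ when $(d,l)=(10,1)$.
\end{rk}

The proof never linearizes at $Q$. The function $v=r^\gamma(1-u)$ solves a heat equation with a purely absorbing cubic term, and we use this in two ways. First, the difference of two solutions is dominated by the linear heat flow. This converts information at the parabolic scale into convergence to $Q$ at a sharp inner scale. Second, a nonlinear frequency is exactly monotone at a singular time. Its limit is the integer $l$, and its monotonicity replaces the bootstrap in the construction.

Several ingredients are borrowed. The expansion in eigenfunctions at the singular steady state, and its matching with $Q$, come from \cite{HV}. The Gaussian energy is that of Giga and Kohn \cite{GK} and Hamilton \cite{Ha}. Our frequency is a nonlinear version of Poon's parabolic form \cite{Po} of Almgren's frequency; monotone quotients for nonlinear diffusion appear already in Berryman and Holland \cite{BH}. The link between uniqueness and the minimizing property of the singular state was studied for harmonic maps by Germain, Ghoul and Miura \cite{GGM}. Removing unstable singularities by one-sided perturbations is an idea of Hardt and Simon \cite{HS} and, for flows, of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}.

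Section \ref{s2} contains the linear theory, the comparison principle and a regularity criterion. Section \ref{s3} describes solutions close to the singular state $u=1$. Section \ref{s4} proves the monotonicity of the frequency, and Section \ref{s5} derives the rates. Section \ref{s6} constructs data for each $l$. Section \ref{s7} proves genericity and completes the proof of Theorem \ref{main}.

\subsection*{Notations}
Put $n:=d-2\ge8$. Then $\gamma$ is the smaller root of $\gamma^2-(n-2)\gamma+n=0$. We have $1<\gamma\le2$, with $\gamma=2$ only for $d=10$. Put $N:=n-2\gamma\ge4$ and $\Delta_m:=\partial_r^2+\frac{m-1}r\partial_r$. For $w:=1-u$ and $v:=r^\gamma w$, equation \eqref{YM} takes the equivalent forms
\begin{align}
\partial_tw&=\Delta_nw+nr^{-2}(w-w^3),\label{w}\\
\partial_tv&=\Delta_Nv-nr^{-2-2\gamma}v^3.\label{v}
\end{align}
The letters $u,w,v$ are always related in this way, also when they carry indices or tildes. We set $W:=1-Q$ and $V_\lambda(r):=r^\gamma W(r/\lambda)$.

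Let $\rho(y):=y^{N-1}e^{-y^2/4}$. The inner product and norm of $L^2_\rho:=L^2((0,\infty),\rho\dd y)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $\hat f:=f/\|f\|$. We write $H^1_\rho:=\{f:f,f'\in L^2_\rho\}$ and $\LL:=-\Delta_N+\frac y2\partial_y$. We fix a smooth cut-off $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Finally, $M\ge1$ always denotes a bound for $|w|$, and implicit constants may depend on it.

\section{On the linearized operator and the comparison principle}\label{s2}

\subsection{Spectrum and heat kernel}
We recall classical facts about Laguerre polynomials and the Bessel semigroup. Let $\kappa_i:=4^i\Gamma(\frac N2+i)/\Gamma(\frac N2)$. The polynomials
\[
\phi_j(y):=\sum_{i=0}^j(-1)^i\binom ji\frac{y^{2i}}{\kappa_i},\qquad j\ge0,
\]
form an orthogonal basis of $L^2_\rho$, and $\LL\phi_j=j\phi_j$. Since $N>2$, the space $C_c^\infty(0,\infty)$ is dense in $H^1_\rho$. For $f=\sum f_j\phi_j\in H^1_\rho$,
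\begin{equation}\label{parseval}
\|f'\|^2=\sum_jjf_j^2\|\phi_j\|^2 .
\end{equation}
In particular $H^1_\rho$ embeds compactly in $L^2_\rho$.

The semigroup $P_t=e^{t\Delta_N}$ satisfies $P_t1=1$. Its kernel with respect to $x^{N-1}\mathrm dx$ is
\[
c_Nt^{-\frac N2}e^{-\frac{r^2+x^2}{4t}}\int_{-1}^1e^{\frac{rx\theta}{2t}}(1-\theta^2)^{\frac{N-3}2}\dd\theta\ \lesssim\ t^{-\frac N2}e^{-\frac{(r-x)^2}{4t}} .
\]
By Cauchy-Schwarz, for $f\in L^2_\rho$ the function $P_tf(r)$ is continuous on $(0,2)\times[0,\infty)$, and
\begin{equation}\label{Pbound}
|P_tf(r)|\le C_\delta e^{C_\delta r^2}\|f\|\qquad\text{for }\delta\le t\le2-\delta .
\end{equation}
We have the polynomial identities
\begin{equation}\label{caloric}
P_t\phi_j(r)=(1-t)^j\phi_j\Big(\frac r{\sqrt{1-t}}\Big),\qquad P_t\phi_j(0)=(1-t)^j,\qquad P_t(r^{2j})(0)=\kappa_jt^j .
\end{equation}
The operator $S(s)f(y):=e^{\gamma s/2}(P_{1-e^{-s}}f)(e^{-s/2}y)$ satisfies $S(s)\phi_j=e^{(\gamma/2-j)s}\phi_j$. Hence it is compact on $L^2_\rho$ for $s>0$.

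\subsection{The ground state}
\begin{lem}\label{ground}
The function $W$ is defined on $[0,\infty)$, positive and decreasing. There is $\alpha\in(0,\infty)$ such that $V_\lambda(r)$ increases to $\alpha\lambda^\gamma$ as $r\to\infty$. For $d=10$, $W=2/(2+r^2)$ and $\alpha=2$.
\end{lem}
\begin{proof}
Locally $Q=r^2U$, where $U$ is the smooth radial solution of $\Delta_{d+2}U+n(3-r^2U)U^2=0$ with $U(0)=\frac12$. Let $V=V_1$. We have
\[
-r^{n-1}W'=n\int_0^rx^{n-3}W(1-W^2)\dd x,\qquad r^{N-1}V'=n\int_0^rx^{N-3}W^2V\dd x .
\]
So $W$ decreases and $V$ increases as long as $0<W<1$, and hence $0<W<1$ for all $r>0$. The first identity gives $-rW'\ge cW$ for $r\ge2$ and some $c\in(0,1)$. Thus $W\lesssim r^{-c}$. The second then gives $V'\lesssim r^{-1-c}V$, so $V$ is bounded. The formula for $d=10$ is checked by substitution.
\end{proof}

\subsection{Comparison and global solutions}
\begin{lem}\label{comp}
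Let $0<R\le\infty$. Let $w_1$ be a classical subsolution and $w_2$ a classical supersolution of \eqref{w} on $(t_0,t_1]\times(0,R)$, both continuous up to $t=t_0$. Suppose that $w_1-w_2$ is bounded above. If $R<\infty$, suppose also that they are continuous up to $r=R$, with $w_1\le w_2$ there. Then
\[
(v_1-v_2)(t)\le P_{t-t_0}\big[1_{(0,R)}(v_1-v_2)_+(t_0)\big].
\]
\end{lem}
\begin{proof}
Let $z$ be the left side minus the right side. Where $z>0$ we have $v_1>v_2$, so $\partial_tz\le\Delta_Nz$ by \eqref{v}. Also $z\le Cr^\gamma$. The function $\varepsilon e^{(2N+5)t}(1+r^4)$ is a strict supersolution of the linear equation. It exceeds $z$ for small $r$, for large $r$, at $r=R$ and at $t=t_0$. Hence there is no first point of contact. Let $\varepsilon\to0$.
\end{proof}

From now on a \emph{solution} is a bounded continuous function $w$ on $[0,\infty)\times(0,\infty)$ which solves \eqref{w} classically for $t>0$. No condition is imposed at $r=0$. Every continuous $w_0$ with $|w_0|\le M$ generates a solution with $|w|\le M$. To see this, solve Dirichlet problems on $(1/j,j)$, use the barriers $\pm M$, and let $j\to\infty$. Rescaled interior estimates give
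\begin{equation}\label{interior}
|\partial_r^jw(t,r)|\le C_j\big(r^{-j}+t^{-j/2}\big).
\end{equation}
By Lemma \ref{comp}, solutions are unique, ordered data give ordered solutions, and any two solutions satisfy
\begin{equation}\label{contr}
|v_1-v_2|(t)\le P_{t-t_0}\,|v_1-v_2|(t_0),\qquad t>t_0\ge0 .
\end{equation}
We shall use this in particular with $v_2=0$ and $v_2=\pm V_\lambda$. By \eqref{interior} and \eqref{contr}, uniform convergence of the data implies convergence of the solutions in $C^\infty_{\rm loc}((0,\infty)^2)$.

\subsection{Regular and singular times}
\begin{definition}
A time $t_*>0$ is \emph{regular with sign} $\sigma\in\{\pm1\}$ if, for some $C$, we have $|1-\sigma w(t,r)|\le Cr^2$ for all $r>0$ and all $t$ near $t_*$. A positive time which is not regular is \emph{singular}.
\end{definition}

The regular times form an open set, on which the sign is locally constant. Near a regular time, $U:=(1-\sigma w)/r^2$ is a bounded solution of
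\begin{equation}\label{U}
\partial_tU=\Delta_{d+2}U+n(3-r^2U)U^2
\end{equation}
on $\mathbb R^{d+2}\setminus\{0\}$. The origin is removable for bounded solutions. So $U$ is smooth on $\mathbb R^{d+2}$ and obeys the usual interior estimates.

\begin{lem}\label{reg}
Let $w$ be a solution, $\sigma\in\{\pm1\}$ and $K:=5M$.

\textnormal{(i)} If $|1-\sigma w(t_0)|\le Br^2$, then $|1-\sigma w(t)|\le2Br^2$ for $0\le t-t_0\le1/(6nB)$.

\textnormal{(ii)} If $t_1\ge KR^2>0$ and $\sigma w(t,R)\ge\frac12$ for $t_1-KR^2\le t\le t_1$, then $|1-\sigma w(t_1,r)|\le Kr^2/R^2$ for all $r>0$.

\textnormal{(iii)} Let solutions $w_k$ with $|w_k|\le M$ converge to $w$ locally uniformly on $(0,\infty)^2$. Let $t_*$ be regular for $w$ with sign $\sigma$. Then, for large $k$, all times in a fixed neighborhood of $t_*$ are regular for $w_k$ with sign $\sigma$. Moreover $(w_k-w)(t_*)/r^2\to0$ in $C^\infty_{\rm loc}(\mathbb R^{d+2})$.
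\end{lem}
\begin{proof}
We may take $\sigma=1$.

(i) The functions $-B$ and $B/(1-3nB(t-t_0))$ are a subsolution and a supersolution of \eqref{U}. Apply Lemma \ref{comp}.

(ii) By scaling and time translation, let $R=1$ and $t_1=K$. Put
\[
\delta(t):=\big((M+1)^{2/3}-\tfrac23t\big)_+^{3/2},\qquad\underline w:=\tfrac12-\delta(t)r^{-3}.
\]
Then $\delta'=-\delta^{1/3}$. The derivative of $x-x^3$ is at most $1$, so $\underline w-\underline w^3\ge\frac38-\delta r^{-3}$. Using $n\ge8$, we obtain
\[
\Delta_n\underline w+\frac n{r^2}(\underline w-\underline w^3)\ge\frac{(2n-15)\delta}{r^5}+\frac{3n}{8r^2}\ge\frac{\delta r^{-2}+r}{r^3}\ge\frac{\delta^{1/3}}{r^3}=\partial_t\underline w .
\]
Also $\underline w(0)\le-M$ on $(0,1]$, and $\underline w(t,1)\le\frac12$. Lemma \ref{comp} gives $w\ge\underline w$ for $r\le1$. Since $\delta(t)=0$ for $t\ge3M$, we have $u\le\frac12$ on $[K-\frac15,K]\times(0,1]$.

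Now let $\tau:=t-K+\frac15\in[0,\frac15]$, $U_b:=b/(\tau+r^2)$ and $x:=r^2/(\tau+r^2)\le1$. Then
\[
\partial_tU_b-\Delta_{d+2}U_b-n(3-r^2U_b)U_b^2=\frac b{(\tau+r^2)^2}\big[2n+7-8x-3nb+nb^2x\big].
\]
The bracket is positive for all $b\le\frac35$. Thus $r^2U_{3/5}$ is a supersolution of \eqref{YM}. It is at least $\frac12$ for $\tau=0$ and for $r=1$, so $u\le r^2U_{3/5}$ for $r\le1$. Likewise $r^2U_{-M}$ is a subsolution which lies below $u$ for all $r>0$. At $t=K$ this gives $-5Mr^2\le u\le3r^2$ for $r\le1$. For $r\ge1$ use $|u|\le M+1$.

(iii) Choose $R$ so small that $w(t,R)\ge\frac34$ for $|t-t_*|\le2KR^2<t_*$. For large $k$, part (ii) gives $|1-w_k|\le Kr^2/R^2$ for $|t-t_*|\le KR^2$. The interior estimates for \eqref{U} give the convergence.
\end{proof}

For $u_0\in X$, small positive times are regular with sign $+1$, by (i). The time $T(u_0)$ of the introduction is the first singular time. If it is finite, (i) shows that $\|r^{-2}u(t)\|_{L^\infty}\to\infty$ as $t\uparrow T(u_0)$.

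\section{Approximation by the linear flow}\label{s3}

Let $w$ be a solution and let $T>0$ be any time. The \emph{self-similar form of $w$ at $T$} is given by
\[
s:=\log\frac T{T-t},\qquad y:=\frac r{\sqrt{T-t}},\qquad\omega(s,y):=w(t,r),\qquad\psi:=y^\gamma\omega .
\]
It satisfies
\begin{equation}\label{psi}
\partial_s\psi+\LL\psi-\frac\gamma2\psi+\frac{n\omega^2}{y^2}\psi=0 .
\end{equation}
In these variables \eqref{contr} reads
\begin{equation}\label{contr2}
|\psi_1-\psi_2|(s)\le S(s-s_0)\,|\psi_1-\psi_2|(s_0).
\end{equation}
For $s_0\ge0$, the \emph{zoom at $s_0$} is the solution
\[
\tilde w(t,r):=w(T-\tau+\tau t,\sqrt\tau\,r),\qquad\tau:=Te^{-s_0}.
\]
It has $\tilde v(0)=\psi(s_0)$, and its self-similar form at time $1$ is $\psi(s_0+\cdot)$.

The next proposition shows that a solution with small $v$ follows the linear flow. The value of the linear flow at $r=0$ determines both the sign and the scale of the bubble.

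\begin{prop}\label{lin}
Let $w_k$ be solutions with $|w_k|\le M$, and let $\psi_k$ be their self-similar forms at time $1$. Let $0<a_k\to0$, and assume that $f_k:=v_k(0)/a_k$ is bounded in $L^2_\rho$.

\textnormal{(i)} For each $s>0$, the sequence $\psi_k(s)/a_k$ is precompact in $L^2_\rho$.

\noindent Assume further that $f_k\to f$ in $L^2_\rho$, and let $h(t,r):=P_tf(r)$.

\textnormal{(ii)} We have $v_k/a_k\to h$ locally uniformly on $(0,2)\times(0,\infty)$. For each $s\ge0$, we have $\psi_k(s)/a_k\to S(s)f$ in $L^2_\rho$.

\textnormal{(iii)} Let $t_k\to t_*\in(0,2)$, and suppose that $h_*:=h(t_*,0)\ne0$. Let $\sigma$ be the sign of $h_*$, and define $\lambda_k$ by $\alpha\lambda_k^\gamma=a_k|h_*|$. Then, for large $k$, the time $t_k$ is regular for $w_k$ with sign $\sigma$, and
\[
y^{-2}\big(\sigma w_k(t_k,\lambda_ky)-W(y)\big)\to0\quad\text{in }C^\infty_{\rm loc}(\mathbb R^{d+2}).
\]
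\end{prop}
\begin{proof}
(i) By \eqref{contr} and \eqref{Pbound},
\begin{equation}\label{dom}
|v_k(t,r)|/a_k\le C_\delta e^{C_\delta r^2}\qquad\text{for }\delta\le t\le2-\delta .
\end{equation}
The function $v_k/a_k$ solves a linear equation with potential $nw_k^2/r^2$, which is locally bounded uniformly in $k$. So $\psi_k(s)/a_k$ is precompact in $C_{\rm loc}(0,\infty)$. It is dominated by $S(s)|f_k|$, which is precompact in $L^2_\rho$. This proves (i).

(ii) Fix $g\in C_c^\infty(0,\infty)$, and let $\tilde v_k$ be the solution with $\tilde v_k(0)=a_kg$. Then $|\tilde v_k|\le a_k\|g\|_\infty$. The error $e_k:=\tilde v_k/a_k-P_tg$ vanishes at $t=0$ and satisfies
\[
|e_k|\le2\|g\|_\infty,\qquad|(\partial_t-\Delta_N)e_k|\le na_k^2\|g\|_\infty^3r^{-2-2\gamma}.
\]
The maximum principle on $r>\varepsilon$ gives
\[
|e_k(t,r)|\le2\|g\|_\infty(\varepsilon/r)^{N-2}+tna_k^2\|g\|_\infty^3\varepsilon^{-2-2\gamma}.
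\]
Letting $k\to\infty$ and then $\varepsilon\to0$, we see that $e_k\to0$ locally uniformly. By \eqref{contr},
\[
|v_k/a_k-h|\le P_t|f_k-g|+|e_k|+P_t|g-f| .
\]
The first assertion follows from \eqref{Pbound} on letting $g\to f$ in $L^2_\rho$. The second follows from the first and (i).

(iii) By Lemma \ref{ground}, $\sigma V_{\lambda_k}/a_k\to h_*$ pointwise and boundedly. Let $(t_k',r_k)\to(t_*,0)$ with $r_k>0$, and let $\tau>0$ be small. Apply \eqref{contr} from time $t_*-\tau$. By \eqref{dom} and dominated convergence,
\[
\limsup_{k\to\infty}\frac{|v_k(t_k',r_k)-\sigma V_{\lambda_k}(r_k)|}{a_k}\le P_\tau|h(t_*-\tau)-h_*|(0)=c\int_0^\infty|h(t_*-\tau,\sqrt\tau y)-h_*|\,\rho\dd y .
\]
The right side tends to $0$ with $\tau$, by continuity of $h$ and \eqref{Pbound}. So the left side is zero. Since $a_k$ is a fixed multiple of $\lambda_k^\gamma$, it follows that
\[
w_k\big(t_k+\lambda_k^2(t-1),\lambda_ky\big)\to\sigma W(y)
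\]
locally uniformly in $(t,y)\in[0,\infty)\times(0,\infty)$. Apply Lemma \ref{reg}(iii) to these solutions at $t=1$.
\end{proof}

\section{Energy estimates and monotonicity of the frequency}\label{s4}

Let $w$ be a solution with $w(0)\not\equiv0$, and let $\psi$ be its self-similar form at some $T>0$. For $s>0$ define
\[
H:=\|\psi\|^2,\qquad D:=\|\partial_y\psi\|^2,\qquad G:=n\|\omega\psi/y\|^2,\qquad\EE:=D-\frac\gamma2H+\frac12G .
\]
Where $H>0$, the \emph{frequency} is
\[
\NN:=\frac{D+G/2}H=\frac\EE H+\frac\gamma2 .
\]
By \eqref{interior}, for $s$ bounded away from $0$,
\begin{equation}\label{om}
|\partial_y^j\omega(s,y)|\le C_j(1+y^{-j}).
\end{equation}
Since $y^{2\gamma}\rho=y^{n-1}e^{-y^2/4}$ and $n\ge8$, these bounds justify all differentiations and integrations by parts below. They show that $H,D,G$ are bounded for $s\ge1$. By dominated convergence, these quantities pass to the limit when $\omega$ converges in $C^1_{\rm loc}$ subject to \eqref{om}. Also, $H$ is continuous up to $s=0$. From \eqref{psi},
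\begin{equation}\label{ids}
\EE'=-2\|\partial_s\psi\|^2,\qquad H'=-2I,\qquad\text{where }I:=-\langle\psi,\partial_s\psi\rangle=\EE+\frac12G .
\end{equation}

\begin{prop}\label{mono}
Suppose that $\EE(s_1)\ge0$ for some $s_1>0$. Then $H>0$ on $[0,s_1]$, and on $(0,s_1]$ we have
\begin{align}
\NN'&\le-2\|\partial_s\hat\psi\|^2-\frac12\Big(\frac GH\Big)^2,\label{Nmono}\\
-(\log H)'&=2\NN-\gamma+\frac GH\ge0 .\label{logH}
\end{align}
\end{prop}
\begin{proof}
Since $\EE$ is nonincreasing, $\EE\ge0$ and $I\ge G/2$ on $(0,s_1]$. As long as $H>0$, \eqref{ids} gives \eqref{logH} and
\[
\NN'=-2\Big(\frac{\|\partial_s\psi\|^2}H-\frac{I^2}{H^2}\Big)-\frac{2I(I-\EE)}{H^2}=-2\|\partial_s\hat\psi\|^2-\frac{IG}{H^2}.
\]
This implies \eqref{Nmono}. Now $H>0$ near $s=0$. Moreover $-(\log H)'\le4\NN$, and $\NN$ is nonincreasing. Hence $H$ cannot reach zero on $[0,s_1]$.
\end{proof}

\begin{lem}\label{sing}
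The time $T$ is singular if and only if $\EE(s)\ge0$ for all $s>0$. In that case $H(s)\to0$, and $\omega(s)\to0$ locally uniformly on $(0,\infty)$, as $s\to\infty$.
\end{lem}
\begin{proof}
By \eqref{ids}, $\int_1^\infty\|\partial_s\psi\|^2\dd s<\infty$. So every sequence $s_k\to\infty$ has a subsequence along which $\omega(s_k+\cdot)$ converges in $C^\infty_{\rm loc}(\mathbb R\times(0,\infty))$ to a function $\omega_*(y)$. This function obeys \eqref{om} and
\[
y^2\Delta_n\omega_*-\tfrac12y^3\omega_*'+n(\omega_*-\omega_*^3)=0 .
\]
We claim that $\omega_*$ is constant. For profiles regular at the origin this is the theorem of \cite{BW}. In general, apply $y\partial_y$ to the equation. For $\eta:=y^{\gamma+1}\omega_*'$ we get
\[
\LL\eta+\Big(1-\frac\gamma2\Big)\eta+\frac{3n\omega_*^2}{y^2}\eta=0 .
\]
Take the inner product with $\eta$. Since $\gamma\le2$, we find $\omega_*\omega_*'=0$. Hence $\omega_*\in\{0,1,-1\}$.

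If $T$ is regular with sign $\sigma$, then $\omega_*=\sigma$. This stationary state has $I=0$, hence $\EE=-G/2<0$. So $\EE(s)<0$ for large $s$.

Conversely, suppose that $\omega_*=\sigma\in\{\pm1\}$ along some sequence $s_k$. Let $t_k$ be the corresponding times, and put $R_k^2:=12nK(T-t_k)$. The points $(t,R_k)$ with $t_k-KR_k^2\le t\le t_k$ correspond to a fixed compact set of values of $(s-s_k,y)$. For large $k$, Lemma \ref{reg}(ii) therefore gives $|1-\sigma w(t_k)|\le Kr^2/R_k^2$. By Lemma \ref{reg}(i), twice this bound holds for a further time $R_k^2/(6nK)=2(T-t_k)$. So $T$ is regular.

Thus, if $T$ is singular, every limit $\omega_*$ is zero. Then $H\to0$ and $\EE$ decreases to $0$.
\end{proof}

\begin{lem}\label{rigid}
Let $w_k$ be solutions with nonzero data and $|w_k|\le M$. Let $\psi_k$ be the self-similar form of $w_k$ at a singular time $T_k$. Suppose that $s_k>0$, that $H_k(s_k)\to0$, and that $\NN_k(s_k)$ and $\NN_k(s_k+1)$ have the same finite limit $\nu$. Then $\nu$ is a positive integer, and a subsequence of $\hat\psi_k(s_k)$ converges in $L^2_\rho$ to $\hat\phi_\nu$ or $-\hat\phi_\nu$.
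\end{lem}
\begin{proof}
The sequence $\hat\psi_k(s_k)$ is bounded in $H^1_\rho$. So a subsequence converges in $L^2_\rho$ to some $f$ with $\|f\|=1$. By \eqref{Nmono},
\[
\int_{s_k}^{s_k+1}\Big(\|\partial_s\hat\psi_k\|^2+(G_k/H_k)^2\Big)\dd s\to0 .
\]
Hence $\hat\psi_k(s_k+1)\to f$, and \eqref{logH} gives $H_k(s_k+1)/H_k(s_k)\to e^{\gamma-2\nu}$. Apply Proposition \ref{lin}(ii) to the zooms at $s_k$, with $a_k=H_k(s_k)^{1/2}$. It yields $S(1)f=e^{\gamma/2-\nu}f$. So $\nu$ is an integer and $f=\pm\hat\phi_\nu$. Finally $\nu\ge\gamma/2>0$.
\end{proof}

\begin{definition}
The \emph{index} of a singular time is $l:=\lim_{s\to\infty}\NN(s)$.
\end{definition}

The limit exists by Proposition \ref{mono} and Lemma \ref{sing}. It is unchanged by scaling and time translation. By Lemma \ref{rigid}, $l$ is a positive integer and the distance from $\hat\psi(s)$ to $\{\pm\hat\phi_l\}$ tends to zero. By continuity in $s$, there is $\sigma\in\{\pm1\}$ such that
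\begin{equation}\label{direction}
\hat\psi(s)\to\sigma\hat\phi_l\quad\text{in }L^2_\rho .
\end{equation}
We also record that, for $0<s\le s'$,
\begin{equation}\label{doubling}
\NN(s)\ge l,\qquad H(s)\ge e^{(2l-\gamma)(s'-s)}H(s').
\end{equation}

\section{Modulation estimates and blow-up rates}\label{s5}

Let $T$ be a singular time of index $l$, and let $\sigma$ be as in \eqref{direction}. Put
\[
a(s):=\sigma\langle\psi(s),\phi_l\rangle/\|\phi_l\|^2 .
\]
Then $a(s)>0$ for large $s$, $a(s)\to0$, and $\psi(s)/a(s)\to\sigma\phi_l$ in $L^2_\rho$. So for any $s_k\to\infty$, Proposition \ref{lin} applies to the zooms at $s_k$, with $a_k=a(s_k)$ and $f=\sigma\phi_l$. Its part (ii) gives
\begin{equation}\label{ratio}
\lim_{s\to\infty}a(s+s')/a(s)=e^{(\gamma/2-l)s'}\qquad\text{for each }s'\in\mathbb R .
\end{equation}
For $t\ne T$ close to $T$, define $\lambda(t)$ by
\begin{equation}\label{lambda}
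\alpha\lambda(t)^\gamma=|T-t|^{\gamma/2}\,a\Big(\log\frac T{|T-t|}\Big).
\end{equation}

\begin{prop}\label{bubble}
All $t\ne T$ close to $T$ are regular. Their sign $\sigma(t)$ is $\sigma$ for $t<T$ and $(-1)^l\sigma$ for $t>T$. As $t\to T$,
\begin{equation}\label{conv}
y^{-2}\big(\sigma(t)w(t,\lambda(t)y)-W(y)\big)\to0\quad\text{in }C^\infty_{\rm loc}(\mathbb R^{d+2}).
\end{equation}
As $r\to0$,
\begin{equation}\label{final}
w(T,r)=(1+o(1))\,\sigma(-1)^l\kappa_l^{-1}\,a\big(\log(T/r^2)\big).
\end{equation}
\end{prop}
\begin{proof}
Let $t_k\to T$ from one side, and zoom at the $s_k$ given by $Te^{-s_k}=2|T-t_k|$. Then $t_k$ becomes the time $\frac12$ or $\frac32$, and $h(t,0)=\sigma(1-t)^l$ by \eqref{caloric}. Proposition \ref{lin}(iii) gives regularity and the sign. It also gives convergence at a scale $\lambda_k$ which, in the original variables, satisfies
\[
\alpha\lambda_k^\gamma=(2|T-t_k|)^{\gamma/2}\,2^{-l}a(s_k).
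\]
By \eqref{ratio}, $\lambda_k/\lambda(t_k)\to1$. This proves \eqref{conv}. For \eqref{final}, use Proposition \ref{lin}(ii) at the point $(1,1)$, where $h=\sigma(-1)^l/\kappa_l$.
\end{proof}

\begin{prop}\label{law}
If $(d,l)\ne(10,1)$, then $e^{(l-\gamma/2)s}a(s)$ has a finite positive limit. If $(d,l)=(10,1)$, then $sa(s)\to2$. In both cases $\lambda$ satisfies \eqref{rate}.
\end{prop}
\begin{proof}
Replacing $w$ by $\sigma w$, assume $\sigma=1$. The inner product of \eqref{psi} with $\phi_l$ gives
\begin{equation}\label{mod}
a'+\Big(l-\frac\gamma2\Big)a=-\frac n{\|\phi_l\|^2}\,\mathcal R,\qquad\mathcal R:=\langle y^{-2}\omega^2\psi,\phi_l\rangle .
\end{equation}

Suppose first that $(d,l)\ne(10,1)$, so that $l>\gamma/2$. Since $G\le2\NN H$, we have $\|\omega\psi/y\|\lesssim a$. Also $\omega^2\lesssim|\omega|^{1/4}=y^{-\gamma/4}|\psi|^{1/4}$. H\"older's inequality gives
\[
\|\omega\phi_l/y\|^2\lesssim\|\psi\|^{1/4}\Big(\int_0^\infty\big(y^{-2-\gamma/4}\phi_l^2\big)^{8/7}\rho\dd y\Big)^{7/8}\lesssim a^{1/4}.
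\]
The integral converges because $\frac87(2+\frac\gamma4)\le\frac{20}7<N$. By Cauchy-Schwarz, $|\mathcal R|\lesssim a^{9/8}$. Hence
\[
(\log a)'=\gamma/2-l+O(a^{1/8}).
\]
Since $a\to0$, it follows that $a$ decays exponentially. The error term is then integrable, which proves the first claim.

Now let $d=10$ and $l=1$. Then $n=8$, $N=4$, $\gamma=\alpha=2$, $\phi_1=1-y^2/8$ and $\|\phi_1\|^2=4$. Equation \eqref{mod} becomes
\[
a'=-2\int_0^\infty\omega^3\phi_1\,y^3e^{-y^2/4}\dd y .
\]
For $y\ge1$ we have $|\omega^3\phi_1|\lesssim y^{-2}|\omega|\psi^2$. Moreover $\sup_{y\ge1}y^{-2}|\omega|\to0$, by Lemma \ref{sing} and $|\omega|\le M$. So this region contributes $o(a^2)$.

For $y\le1$, estimates \eqref{contr2}, \eqref{Pbound} and \eqref{ratio} give $|\psi(s,y)|\lesssim\|\psi(s-1)\|\lesssim a(s)$. Put $\mu^2:=a(s)/2$, so that $\mu=\lambda(t)/\sqrt{T-t}$, and substitute $y=\mu\xi$. Then $|\omega(s,\mu\xi)|\lesssim\min(1,\xi^{-2})$ for $\xi\le1/\mu$. By \eqref{conv}, $\omega(s,\mu\xi)\to W(\xi)$. Dominated convergence yields
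\[
\mu^{-4}\int_0^1\omega^3\phi_1\,y^3e^{-y^2/4}\dd y\to\int_0^\infty\frac{8\xi^3}{(2+\xi^2)^3}\dd\xi=1 .
\]
Hence $a'=-(\frac12+o(1))a^2$, that is, $(1/a)'\to\frac12$. This gives $sa(s)\to2$. Inserting the asymptotics of $a$ in \eqref{lambda} gives \eqref{rate}.
\end{proof}

\section{Description of initial data and the topological argument}\label{s6}

Fix $l\ge1$. For $p\in[-1,1]^{l-1}$, small $\mu>0$ and $\|q_0\|_X\le\mu^3$, define
\begin{equation}\label{data}
\Theta_p(r):=\phi_l(r)+\sum_{j=1}^{l-1}p_j\frac{r^{2j}}{\kappa_j},\qquad u_0:=\chi\big(\mu^{\frac1{2l}}r\big)\Big(1-W\Big(\frac r\mu\Big)\Theta_p(r)\Big)+q_0 .
\end{equation}
With constants independent of $\mu$, $p$ and $q_0$, we have
\begin{equation}\label{databd}
|w_0|\le M,\qquad|u_0|\le B\mu^{-2}r^2,\qquad|v_0-V_\mu|\lesssim\mu^\gamma(r^2+r^{4l+2}).
\end{equation}
For the first bound, note that $W(r/\mu)\lesssim\mu$ and $|\Theta_p|\lesssim\mu^{-1}$ when $1\le r\le2\mu^{-1/(2l)}$. The second follows from $\Theta_p(0)=1$ when $r\le\mu$, and from the first when $r\ge\mu$. The third follows from $V_\mu\le\alpha\mu^\gamma$ when $r\le\mu^{-1/(2l)}$. For larger $r$ it follows from $r^\gamma\le\mu^\gamma r^{4l+2}$.

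As $\mu\to0$, we have $v_0/(\alpha\mu^\gamma)\to\Theta_p$ locally uniformly on $(0,\infty)$, uniformly in $p$ and $q_0$. By \eqref{databd} this convergence is dominated by a polynomial. It therefore holds in $L^2_\rho$, also after a dilation by a factor in $[\frac12,2]$.

\begin{lem}\label{short}
There is $t_0>0$ such that $T(u_0)\ge t_0$ for all data \eqref{data} with $\mu$ small.
\end{lem}
\begin{proof}
By \eqref{contr} and \eqref{databd}, $|v(t,r)-V_\mu(r)|\lesssim\mu^\gamma(t+r^2)$ for $t,r\le1$. Fix $\theta\in(0,1)$ with $W(\theta)\ge\frac34$ and $K\theta^2<1/(6nB)$. Then
\[
w(t,\theta\mu)\ge\tfrac34-C\theta^{-\gamma}(t+\mu^2)\ge\tfrac12\qquad\text{for }0\le t\le t_0,
\]
if $t_0$ and $\mu$ are small. Lemma \ref{reg}(ii) bounds $|u|/r^2$ on $[K\theta^2\mu^2,t_0]$. Lemma \ref{reg}(i) bounds it on $[0,\mu^2/(6nB)]$. These intervals overlap.
\end{proof}

We treat the expected blow-up time as one more parameter. Let $\Omega:=[\frac12,\frac32]\times[-1,1]^{l-1}$. For $(T,p)\in\Omega$ write
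\[
\Theta_p(\sqrt T\,y)=\sum_{j=0}^lb_j(T,p)\phi_j(y),\qquad b:=(b_0,\dots,b_{l-1}).
\]

\begin{lem}\label{degree}
The only zero of $b:\Omega\to\mathbb R^l$ is $(1,0)$, and the Brouwer degree of $b$ at $0$ is $\pm1$.
\end{lem}
\begin{proof}
Apply $P_t$ and evaluate at the origin. By \eqref{caloric},
\[
(1-Tt)^l+\sum_{j=1}^{l-1}p_j(Tt)^j=\sum_{j=0}^lb_j(1-t)^j .
\]
Suppose $b=0$. The constant terms give $b_l=1$. The coefficients of $t^l$ give $T=1$, and then $p=0$. The same three comparisons, made in the differentiated identity, show that the differential of $b$ at $(1,0)$ is injective.
\end{proof}

\begin{prop}\label{exist}
For all sufficiently small $\mu$ and all $\|q_0\|_X\le\mu^3$, there is $p\in[-1,1]^{l-1}$ such that the solution with data \eqref{data} blows up, and its first singular time has index $l$.
\end{prop}
\begin{proof}
It suffices to take arbitrary sequences $\mu_k\to0$ and $\|q_{0,k}\|_X\le\mu_k^3$, and to find $p$ for all large $k$. Put $a_k:=\alpha\mu_k^\gamma$. For $(T,p)\in\Omega$, let $\psi_k$ be the self-similar form at $T$ of the solution with parameters $(\mu_k,q_{0,k},p)$. If $(T_k,p_k)\to(T,p)$, then Proposition \ref{lin}(ii), applied to the zooms at $0$, gives
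\begin{equation}\label{limit}
\frac{\psi_k(s)}{a_k}\to T^{-\gamma/2}\sum_{j=0}^le^{(\gamma/2-j)s}b_j(T,p)\phi_j\quad\text{in }L^2_\rho,\qquad s\ge0 .
\end{equation}

\emph{Step 1. If, along a subsequence, the parameters $(T_k,p_k)\in\Omega$ satisfy $\NN_k(1)\ge l$, then $(T_k,p_k)\to(1,0)$ and $\NN_k(1)\to l$.}

We may assume $(T_k,p_k)\to(T,p)$. Since $l\ge\gamma/2$, we have $\EE_k(1)\ge0$. Proposition \ref{mono} and \eqref{limit} give
\[
e^{2l-\gamma}\le e^{2\NN_k(1)-\gamma}\le\frac{H_k(0)}{H_k(1)}\longrightarrow\frac{\sum_{j\le l}b_j^2\|\phi_j\|^2}{\sum_{j\le l}e^{\gamma-2j}b_j^2\|\phi_j\|^2}\le e^{2l-\gamma}.
\]
Equality at the right end forces $b(T,p)=0$. The claim follows from Lemma \ref{degree}.

\emph{Step 2. Construction of a singular time of index $l$.}

For $s\ge1$ define
\[
\Phi_{k,s}:\Omega\to\mathbb R^l,\qquad\Phi_{k,s}(T,p):=\big(a_k^{-1}\langle\psi_k(s),\phi_j\rangle\big)_{0\le j<l}.
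\]
This is continuous in $(s,T,p)$. At a zero of $\Phi_{k,s}$, \eqref{parseval} gives $D_k(s)\ge lH_k(s)$, and so $\EE_k(s)\ge0$. Proposition \ref{mono} then shows that $\NN_k\ge l$ on all of $(0,s]$. By Step 1, once $k$ is large, none of the maps $\Phi_{k,s}$, $s\ge1$, vanishes on $\partial\Omega$. They therefore have the same degree.

By \eqref{limit}, $\Phi_{k,1}$ converges uniformly on $\Omega$ to a map whose components are positive multiples of those of $b$. So the common degree is $\pm1$ for large $k$.

Fix such a $k$. Take a zero of $\Phi_{k,s}$ for each $s$, and let $(T_k,p_k)$ be a limit point of these zeros as $s\to\infty$. By continuity, these parameters satisfy $D_k+G_k/2\ge lH_k$ for every $s>0$. By Lemma \ref{sing}, $T_k$ is singular, and
\begin{equation}\label{pinch}
l\le\NN_k(s)\le\NN_k(1)\qquad\text{for }s\ge1 .
\end{equation}
Step 1 gives $(T_k,p_k)\to(1,0)$ and $\NN_k(1)\to l$. The index of $T_k$ is an integer, so it equals $l$ for large $k$.

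\emph{Step 3. For large $k$, $T_k$ is the first singular time.}

Otherwise, along a subsequence, there are singular times $T_k'<T_k$. By Lemma \ref{short} we may assume $T_k'\to t_*\in(0,1]$. We have $v_k(0)/a_k\to\phi_l$ and $P_t\phi_l(0)=(1-t)^l$. So Proposition \ref{lin}(iii) forces $t_*=1$.

Define $s_k\to\infty$ by $T_ke^{-s_k}=2(T_k-T_k')$. By \eqref{logH}, $H_k(s_k)\le H_k(0)\to0$. By \eqref{pinch} and Lemma \ref{rigid}, a subsequence of $\hat\psi_k(s_k)$ converges to $\pm\hat\phi_l$. Proposition \ref{lin}(iii) now shows that, for large $k$, the time $\frac12$ is regular for the zoom at $s_k$. That time corresponds to $T_k'$, a contradiction.
\end{proof}

\section{Stability, one-sided perturbations and conclusion}\label{s7}

In the next two propositions, $u_0\in\BB$, $T=T(u_0)$ has index $l$, and $u_{0,k}\to u_0$ in $X$. We write $T_k:=T(u_{0,k})\in(0,\infty]$. The times before $T$ have sign $+1$, so $\sigma=1$ in Proposition \ref{bubble}. Use Lemma \ref{reg}(i) near $t=0$, and Lemma \ref{reg}(iii) on compact subsets of $(0,T)$. This gives
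\begin{equation}\label{lsc}
\liminf_{k\to\infty}T_k\ge T .
\end{equation}

\begin{prop}\label{open}
If $l=1$, then $T_k\to T$, and $T_k$ has index $1$ for large $k$.
\end{prop}
\begin{proof}
By Proposition \ref{bubble}, every $t>T$ close to $T$ is regular for $w$ with sign $-1$. By Lemma \ref{reg}(iii), the same holds for $w_k$ when $k$ is large. The sign of $w_k$ is $+1$ on $(0,T_k)$, so $T_k<t$. Together with \eqref{lsc}, this gives $T_k\to T$.

Fix $s$ with $\NN(s)<2$. The frequency $\NN_k(s)$ of $w_k$ at $T_k$ converges to $\NN(s)$. By \eqref{doubling}, the index of $T_k$ is less than $2$ for large $k$.
\end{proof}

\begin{prop}\label{dense}
Let $l$ be arbitrary. If $u_{0,k}\ge u_0$ and $u_{0,k}\ne u_0$, then for large $k$ the time $T_k$ is finite and has index $1$.
\end{prop}
\begin{proof}
It suffices to prove the conclusion along a subsequence of any such sequence. Let $\psi$ and $\psi_k$ be the self-similar forms of $w$ and $w_k$ at the same time $T$. The difference $\zeta_k:=\psi-\psi_k$ solves
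\begin{equation}\label{zeta}
\partial_s\zeta_k+\LL\zeta_k=\Big(\frac\gamma2-\frac n{y^2}(\omega^2+\omega\omega_k+\omega_k^2)\Big)\zeta_k .
\end{equation}
By comparison and the strong maximum principle, $\zeta_k>0$ for $s>0$.

Let $a(s)$ be the amplitude of $\psi$ from Section \ref{s5}, and fix $s_*$ with $a>0$ on $[s_*,\infty)$. Let $s_k$ be the first $s\ge s_*$ at which one of the inequalities
\begin{equation}\label{exit}
\|\zeta_k(s)\|<2^{-l}\|\phi_0\|\,a(s),\qquad T_k>T-\tfrac12Te^{-s}
\end{equation}
fails. By \eqref{contr2} and \eqref{lsc}, $s_k\to\infty$.

\emph{Step 1. Each $s_k$ is finite.}

Suppose that $s_k=\infty$. Then $\zeta_k(s)$ and $\psi_k(s)$ tend to $0$ in $L^2_\rho$. By \eqref{om}, both $\omega$ and $\omega_k$ tend to $0$ locally uniformly.

The constant $\phi_0$ can be approximated in $H^1_\rho$ by functions in $C_c^\infty(0,\infty)$. So there is a compact interval $J\subset(0,\infty)$ on which the first Dirichlet eigenvalue of $\LL$ is less than $\gamma/4$. Let $\varphi\ge0$ be the eigenfunction, and put $m(s):=\int_J\zeta_k\varphi\rho\dd y>0$. Integrating by parts, and using $\zeta_k>0$ on $\partial J$, we get $\int_J(\LL\zeta_k)\varphi\rho\dd y\le\frac\gamma4m$. By \eqref{zeta}, $m'\ge0$ for large $s$. This contradicts $m\to0$.

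\emph{Step 2. Along a subsequence, $\zeta_k(s_k)/a(s_k)$ converges in $L^2_\rho$ to a constant $c_0\in[0,2^{-l}]$.}

By \eqref{ratio} and \eqref{exit}, the sequence $\psi_k(s_k-j)/a(s_k)$ is bounded in $L^2_\rho$ for each integer $j\ge0$. Apply parts (i) and (ii) of Proposition \ref{lin} to the zooms of $w_k$ and $w$ at the times $s_k-j$, and take a diagonal subsequence. We obtain $\zeta_k(s_k-j)/a(s_k)\to z_j$ in $L^2_\rho$ for every $j\ge0$, where
\[
z_j\ge0,\qquad\|z_j\|\le2^{-l}\|\phi_0\|e^{(l-\gamma/2)j},\qquad z_0=S(j)z_j .
\]
Write $z_0=\sum_ic_i\phi_i$. Then $z_j=\sum_ic_ie^{(i-\gamma/2)j}\phi_i$, and the growth bound forces $c_i=0$ for $i>l$. If $z_0\ne0$, let $i$ be the largest index with $c_i\ne0$. Then
\[
c_i\phi_i=\lim_{j\to\infty}e^{(\gamma/2-i)j}z_j\ge0 .
\]
For $i\ge1$ this contradicts $\langle\phi_i,\phi_0\rangle=0$. So $z_0=c_0$, and $0\le c_0\le2^{-l}$.

\emph{Step 3. Location of the first singular time.}

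Let $\tilde w_k$ be the zoom of $w_k$ at $s_k$, and let $\tilde T_k$ be the time corresponding to $T_k$. For large $k$, both inequalities in \eqref{exit} hold weakly at $s_k$, and one of them is an equality. In particular $\tilde T_k\ge\frac12$. Proposition \ref{lin} applies to $\tilde w_k$ with $a_k=a(s_k)$ and
\[
f=\phi_l-c_0,\qquad h(t,0)=(1-t)^l-c_0 .
\]
If the first inequality is an equality for infinitely many $k$, then $c_0=2^{-l}$. Otherwise $\tilde T_k=\frac12$ is singular for all large $k$. Then Proposition \ref{lin}(iii) gives $h(\frac12,0)=0$, and again $c_0=2^{-l}$.

Consequently $h(t,0)<0$ for $\frac12<t<1$. By Proposition \ref{lin}(iii), each such $t$ is regular for $\tilde w_k$ with sign $-1$ when $k$ is large. So $\tilde T_k<t$. Hence $\tilde T_k\to\frac12$.

\emph{Step 4. The index.}

Let $l_k$ be the index of $\tilde T_k$, and put $Y_k(\tau):=\|\tilde v_k(\tilde T_k-\tau,\sqrt\tau\,\cdot)\|^2$. The second inequality in \eqref{doubling}, for $\tilde w_k$ at $\tilde T_k$, gives
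\[
Y_k(2\tau)\ge4^{l_k}Y_k(\tau).
\]
Fix $\tau>0$ small. By Proposition \ref{lin}(ii), \eqref{dom} and dominated convergence,
\[
Y_k(\tau)/a_k^2\to Y(\tau):=\|h(\tfrac12-\tau,\sqrt\tau\,\cdot)\|^2 .
\]
A polynomial in $(t,r^2)$ which solves $\partial_th=\Delta_Nh$ is determined by its values at $r=0$. Since $h(\frac12-\tau,0)=(\frac12+\tau)^l-2^{-l}$, it follows that
\[
h(\tfrac12-\tau,\sqrt\tau\,y)=\sum_{i=1}^l\binom li2^{i-l}\tau^i\phi_i(y).
\]
Therefore $Y(2\tau)/Y(\tau)\to4$ as $\tau\to0$. Choosing $\tau$ small, we get $4^{l_k}<16$ for large $k$. Thus $l_k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_0\in X$. Existence and uniqueness of the global bounded solution were shown in Section \ref{s2}. Its singular times form a closed set which stays away from $0$. They are isolated by Proposition \ref{bubble}, so they have no finite accumulation point.

At a regular time with sign $\sigma(t)$, the function $1-\sigma(t)w$ is smooth, and it equals $u$ or $2-u$. Near a singular time $T$ of index $l$, put
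\[
q(t,y):=W(y)-\sigma(t)w(t,\lambda(t)y).
\]
Since $|q|\le M+1$, \eqref{conv} gives $\sup_y|q(t,y)|/y^2\to0$ as $t\to T$. Proposition \ref{law} gives \eqref{rate}, and Proposition \ref{bubble} gives the rule for the sign. This proves (iv) and the first statement of (i). By \eqref{decomp}, $\|r^{-2}u(t)\|_{L^\infty}$ is comparable to $\lambda(t)^{-2}$ as $t\uparrow T(u_0)$. Hence the integer in (i) is unique, and it is the index of $T(u_0)$.

Suppose next that $u_0$ vanishes for large $r$, and let $T=T(u_0)$. On $r\ge1$, $u$ is a bounded solution of a linear equation with bounded coefficients. So $|u|\le Ce^{Ct-r}$ there. Interior estimates and \eqref{interior} then give $|\partial_r^ju|\le C_jr^{-j}$ for all $r>0$ and $T/2\le t<T$. The stationary solution $Q$ obeys the same bounds, by \eqref{interior}. Therefore $|\nabla^mq(t,y)|\le C_my^{-m}$, which is square integrable at infinity against $y^{d-3}\mathrm dy$ when $m>\frac{d-2}2$. On bounded sets, $\nabla^mq\to0$ uniformly by \eqref{conv}. This completes (i).

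The data \eqref{data} have the form $u_*+q_0+\sum_jp_jg_j$, with $u_*$ and $g_j$ smooth and compactly supported. So (ii) is Proposition \ref{exist} for one fixed small $\mu$, with $\varepsilon=\mu^3$. Finally, (iii) follows from Propositions \ref{open} and \ref{dense}.
\end{proof}

\end{document}
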